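# Finite symplectic group actions on the projective plane and the toric del Pezzo surfaces are standard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite group of symplectomorphisms of $\mathbb{CP}^2$ is conjugate to a subgroup of $PU(3)$ by a Hamiltonian diffeomorphism. The corresponding statement holds on all five monotone toric del Pezzo surfaces, and the group may contain anti-symplectic elements. This answers a question of W. Chen and, for these surfaces, a question of Brendel, Kim and Moon.

## 1. Introduction

Let $X$ be $\mathbb{CP}^2$, the quadric $\mathbb{CP}^1\times\mathbb{CP}^1$, or the blow-up $\mathbb D_k$ of $\mathbb{CP}^2$ at $k\le3$ general points. Let $\mathcal K$ be a maximal compact subgroup of the group of holomorphic and antiholomorphic automorphisms of $X$. Let $\omega$ be a Kähler form in the class $c_1(X)$ that $\mathcal K$ preserves up to sign. For the plane, $\mathcal K=PU(3)\rtimes\mathbb Z_2$ and $\omega$ is a Fubini–Study form.

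**Theorem.** *Let $G$ be a finite group of diffeomorphisms of $X$ with $g^*\omega=\pm\omega$ for all $g\in G$. There is a Hamiltonian diffeomorphism $\phi$ with $\phi G\phi^{-1}\subset\mathcal K$.*

Symplectic forms on $\mathbb{CP}^2$ are unique up to diffeomorphism and scale [Gr, Ta], so we obtain:

**Corollary 1.** *Every finite group action on $\mathbb{CP}^2$ that preserves a symplectic form is equivariantly symplectomorphic to a linear action.*

**Corollary 2.** *Every anti-symplectic involution of $(X,\omega)$ is conjugate to an antiholomorphic involution by a Hamiltonian diffeomorphism.*

### Previous results

Chen [Ch, §2] proved two results on $\mathbb{CP}^2$. A symplectic action with a fixed point, free on a punctured neighbourhood of that point, is smoothly linear. A cyclic or metacyclic symplectic action with a fixed point is symplectically linear. He asked whether the pseudofree metacyclic actions without a fixed point are at least smoothly linear. Chen, Li and Wu [CLW] record that this remained open, and call classification up to equivariant symplectomorphism the most fundamental problem of their study. Chiang and Kessler [CK] treated homologically trivial cyclic actions on rational ruled surfaces.

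Corollary 1 removes all hypotheses on the group and its fixed points. In particular it covers the imprimitive, Hessian, icosahedral, Klein and Valentiner groups.

Kim and Moon [KM] proved Corollary 2 for involutions of the quadric that fix a sphere. Kharlamov and Shevchishin classified anti-symplectic involutions of rational surfaces up to the weaker relation of deformation; see [BKM], and [KM] for the remark that their scheme adapts to the quadric. Brendel, Kim and Moon [BKM] determined the homological actions and fixed loci for the five surfaces above. They asked whether every anti-symplectic involution is Hamiltonian conjugate to a real structure.

### Method

The idea of [KM] is to choose an almost complex structure respected by the symmetry. The symmetry then permutes Gromov's foliations, positivity of intersections turns the leaves into equivariant coordinates, and an equivariant Moser argument finishes the proof. Equivariant foliations are also used in [Ch].

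A group without a fixed point on $\mathbb{CP}^2$ preserves no pencil of lines. We find the foliations instead on a birational model of $X/W$, for a suitable normal subgroup $W$. For imprimitive groups we get two foliations with a common section, as in [KM]. For primitive groups we get one foliation with four marked points on each leaf. A hyperbolic area count shows that their cross-ratio can be deformed into a local coordinate on the leaf space. The algebraic model for this step is the Lyashko–Looijenga covering [Be].

## 2. Tools

Write $g^*\omega=\epsilon(g)\omega$ and $G_+=\ker\epsilon$. On any $G$-manifold, an almost complex structure or a 2-form is *invariant* if each $g$ multiplies it by $\epsilon(g)$. An almost complex structure is *tame* if some symplectic form tames it. If the structure is invariant, averaging makes the form invariant.

Curves are closed and pseudoholomorphic. A *$(k)$-sphere* is an embedded holomorphic sphere of self-intersection $k$. Normal crossing curves have embedded components. We freely use positivity of intersections, adjunction, automatic transversality and Gromov compactness [MS].

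An *averaged chart* at a point $x$ with stabilizer $H$ is a chart $|H|^{-1}\sum_h (dh_x)^{-1}\circ\varphi\circ h$. Here $\varphi$ is a chart with values in the tangent space and $d\varphi_x=\mathrm{id}$. It linearizes $H$, and it is holomorphic if $\varphi$ is. If $\varphi$ maps the branches of an invariant normal crossing curve to their tangent lines, so does the averaged chart. We always choose $\varphi$ in this way.

Fix an invariant $\omega$-tame $J$ on $X$, constructed from a $G$-invariant metric.

### Interpolation

For a real endomorphism $A$ without real eigenvalues, put
$$\nu(A)=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}(s-A)^{-1}\,ds .$$
This operator acts by $\pm i$ on the generalized eigenspaces in the upper and lower half planes, so it is a complex structure (compare [Go]). It is smooth and odd in $A$, commutes with conjugation, and preserves $A$-invariant subspaces.

Suppose a 2-form satisfies $\Omega(w,Aw)>0$ for all $w\ne0$. Then $\Omega$ tames $\nu(A)$, because $\Omega(v,(s-A)^{-1}v)=\Omega(w,Aw)$ for $v=(s-A)w$. Thus two structures $J,J'$ tamed by $\Omega$ can be *interpolated* by $\nu((1-\chi)J+\chi J')$, where $0\le\chi\le1$ is a $G$-invariant function. The result is $\Omega$-tame, is invariant if $J$ and $J'$ are, and retains their common holomorphic curves.

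**Lemma 2.1** (compare [Si]). *The following can be achieved by invariant, arbitrarily $C^0$-small changes of an invariant almost complex structure $J$.*

*(a) Make $J$ integrable near a finite invariant set, changing it only near that set and keeping a given invariant normal crossing curve holomorphic.*

*(b) Suppose $J$ is integrable near an invariant finite union $D$ of curves and points. Let $C$ be an invariant finite union of embedded curves, such that $C\cap D$ is finite and contains all intersections between components of $C$. Make $J$ integrable near $C$, without changing it along $C$ or on a fixed neighbourhood of $D$.*

*Proof.* For (a), interpolate with the constant structure in averaged charts.

For (b), treat one component $C_0$ equivariantly for its stabilizer, and transport the result by $G$. Choose an invariant Hermitian metric that is Euclidean in averaged holomorphic charts straightening $C_0$ at the points of $C_0\cap D$. Give the normal bundle an invariant complex connection that is trivial in these charts. Its total space is then a complex surface. The exponential map carries this complex structure to one that agrees with $J$ along $C_0$ and near $C_0\cap D$. Interpolate in a thin neighbourhood of $C_0$. ∎

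Call a surjective pseudoholomorphic map $\pi:Z\to Z'$ of closed connected four-manifolds *admissible* if there is a compact set $A\subset Z'$ such that:

- both structures are integrable near $A$ and $\pi^{-1}(A)$;
- these two sets are analytic of dimension at most one;
- $\pi$ is a covering over $Z'\setminus A$.

**Lemma 2.2.** *If $\pi$ is admissible, then $Z$ is tame if and only if $Z'$ is tame.*

*Proof.* By Sullivan [Su], a closed almost complex manifold is tame if and only if it carries no nonzero exact positive current of bidimension $(1,1)$.

Suppose $Z'$ is tame, and let $T$ be an exact positive current on $Z$. Then $\pi_*T=0$, so $T$ is supported on $\pi^{-1}(A)$. By the support theorem for closed positive currents, $T$ is a nonnegative combination of curves, and $\pi$ must contract them. Contracted curves have negative definite intersection matrix, so $T=0$.

Suppose $Z$ is tame, and let $T$ be an exact positive current on $Z'$. Define the closed positive current $\pi^*T$ using local plurisubharmonic potentials near $A$ and the covering elsewhere. Patching the potentials gives $T=T'+dd^cu$, where $u$ is supported in the integrable region and $T'$ is smooth near $A$. The exact current $T'$ has a primitive that is smooth near $A$, by Hodge theory and elliptic regularity. Hence $\pi^*T=\pi^*T'+dd^c(u\circ\pi)$ is exact, and so it vanishes. Since $\pi_*\pi^*T=(\deg\pi)T$, we get $T=0$. ∎

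### Quotients

Let $W\subset G_+$ be normal in $G$, and suppose $J$ is integrable near all points with nontrivial $W$-stabilizer. Let $Y\to X/W$ be an equivariant resolution, possibly with further blow-ups in the integrable region. Normalize the main component of $X\times_{X/W}Y$ and take its minimal resolution. This gives equivariant admissible maps
$$X\xleftarrow{\ \beta\ }\tilde X\xrightarrow{\ \pi\ }Y,\tag{1}$$
where $\beta$ is a sequence of blow-ups of $G$-orbits. All these operations take place in complex analytic regions. By Lemma 2.2, $\tilde X$ and $Y$ are tame.

We write $J$ for all the induced structures. Our later small changes of $J$ on $Y$ are supported in fixed compact sets over which $\pi$ and $\beta$ are local diffeomorphisms. They therefore lift to small changes on $X$, and $\omega$ continues to tame $J$.

**Lemma 2.3** (Thurston's argument). *Let $J$ be tame and let $I$ be another almost complex structure on a closed manifold. Let $\theta$ be a closed 2-form with $\theta(v,Jv)\ge0$ and $\theta(v,Iv)\ge0$ for all $v$. Suppose $v\wedge Iv$ is a positive multiple of $v\wedge Jv$ whenever $v\neq0$ and $\theta(v,Iv)=0$. Then one symplectic form tames both $I$ and $J$.*

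*Proof.* Let $\Omega$ tame $J$. On the unit sphere bundle, $\Omega(v,Iv)>0$ on the zero set of $\theta(v,Iv)$. By compactness, $\Omega+c\theta$ tames both structures for large $c$. ∎

Say that $J$ is *straightenable relative to a curve $D$* if a smooth path of invariant tame structures joins $J$ to an integrable structure, with $D$ holomorphic throughout.

**Lemma 2.4.** *Let $\beta:\tilde X\to X$ be a sequence of equivariant blow-ups in the region where $J$ is integrable. Let $D\subset X$ be an invariant normal crossing curve, possibly empty, and let $\tilde D$ be the union of $\beta^{-1}(D)$ and the exceptional curves. Suppose $\tilde X$ has an invariant integrable structure $I$ for which $\tilde D$ is holomorphic, and one symplectic form tames both $I$ and $J$. Then $J$ is straightenable on $X$ relative to $D$.*

*Proof.* Interpolation gives a path $J_u$, $u\in[0,1]$, from $J$ to $I$ that keeps $\tilde D$ holomorphic. It suffices to push such a path down through the blow-up of one orbit. Let $Z$ be the blown-up manifold, $E$ the exceptional locus, and $N=TZ|_E/TE$. Each component of $E$ meets at most two other branches of the configuration.

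For $i=0,1$, the structure $J_i$ is integrable near $E$ and makes $N$ a holomorphic line bundle. Contract $E$ and take averaged holomorphic charts at the image points. This gives an equivariant $J_i$-holomorphic tubular neighbourhood $\phi_i$, defined near the zero section of $N$, that maps the fibres over the nodes into the other branches.

Choose an invariant metric for which those branches are totally geodesic near the nodes. Write $\phi_i=\exp(s_i+r_i)$, where $s_i:N\to TZ|_E$ is a linear splitting and $r_i$ vanishes to second order. Let $s_u$ be the $J_u$-linear part of $(1-u)s_0+us_1$, and put
$$\phi_u=\exp\big(s_u+(1-u)r_0+ur_1\big).$$
These are equivariant tubular neighbourhoods that behave in the same way at the nodes.

Choose a smooth family of invariant complex connections on $(N,J_u)$ inducing the given holomorphic structures at $u=0,1$. We obtain holomorphic line bundles $N_u$. Under $\phi_u$, the complex structure of $N_u$ agrees with $J_u$ along $E$. By interpolating in a thin neighbourhood, we may assume that they agree near $E$. This preserves tameness, the configuration, and the endpoints of the path.

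Over each component of $E$, the blow-down of $N_u$ is the two-dimensional vector space $H^0(N_u^*)^*$. These spaces form a smooth bundle over $[0,1]$, since $H^1(N_u^*)=0$. So the blow-downs of $(Z,J_u)$ form a smooth family of almost complex $G$-manifolds with normal crossing curves. They are tame by Lemma 2.2. Trivialize the family by an invariant lift of $\partial_u$ tangent to the curves. ∎

**Lemma 2.5.** *Let $Z$ be a closed connected tame four-manifold with $b_2=2$ that contains a $(0)$-sphere $F$. The spheres in the class $F$ are the fibres of a smooth bundle $f:Z\to B$, called a ruling. If $J$ is integrable near a fibre, then near that fibre $f$ is holomorphically the projection of $\mathrm{disc}\times\mathbb{CP}^1$.*

*Proof.* Every component of a stable curve in the class $F$ has zero intersection with $F$. Its class is therefore $aF$ with $a>0$. Since $K\cdot aF+(aF)^2=-2a$ is even, $a$ is an integer. So no breaking occurs, and the Gromov–McDuff argument gives the bundle [Mc; MS, §9.4]. In a complex surface, a $(0)$-sphere has a product neighbourhood, whose slices must be fibres. ∎

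By uniformization with parameters, a ruling has smooth local trivializations that are holomorphic on each fibre.

### Reduction to straightening

By monotonicity, every exceptional class of $X$ contains a unique $(-1)$-sphere. On the quadric and on $\mathbb D_1$, the fibre classes contain $(0)$-spheres [Gr, Mc, AM]. Define a curve $D_X$ as follows:

- on $\mathbb{CP}^2$, it is empty;
- on the quadric, it consists of one fibre of each ruling;
- on $\mathbb D_1$, it consists of the $(-1)$-sphere and one fibre;
- on $\mathbb D_2$ and $\mathbb D_3$, it consists of all $(-1)$-spheres, which form a chain of three and a hexagon respectively.

**Proposition 2.6.** *If some invariant $\omega$-tame $J$ is straightenable relative to $D_X$, then the Theorem holds for $G$.*

*Proof.* Let $J_u$ be the path. We first show that each $J_u$ is tamed by a form in the class $c_1$. On the plane this is a matter of scaling.

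In the other cases, $c_1$ lies in the interior of the cone spanned by the fibre classes $F_i$ and the line classes $H,H'$. Indeed these classes span $H^2$, and $c_1$ equals, respectively,
$$F_1+F_2,\qquad 2H+F_1,\qquad H+F_1+F_2,\qquad \tfrac12(H+H'+F_1+F_2+F_3).$$
Each of these fibre and line classes is represented by a chain in $D_X$. A nodal curve whose components have positive Chern number can be smoothed [Si]. So each class contains a $(0)$-sphere or a $(1)$-sphere for $J_u$.

Near such a sphere the moduli space is smooth and the evaluation map is a submersion. As in [Gr], average the currents of integration against a bump density on the moduli space. This gives a smooth closed form $\theta$ in the same class with $\theta(v,J_uv)\ge0$. Adding a suitable nonnegative combination of these forms to a small multiple of a taming form gives a taming form in the class $c_1$.

In particular, $(X,J_1)$ is a del Pezzo surface, by Nakai's criterion. It is therefore biholomorphic to the standard $X$. By conjugacy of maximal compact subgroups, some biholomorphism $\psi$ carries $G$ into $\mathcal K$.

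Taming forms are a convex set. So averaging and a partition of unity in $u$ give invariant symplectic forms $\omega_u$ in the class $c_1$, with $\omega_0=\omega$ and $\omega_1=\psi^*\omega$. Choose primitives $\alpha_u$ of $\dot\omega_u$ with $g^*\alpha_u=\epsilon(g)\alpha_u$. The Moser flow then commutes with $G$, as in [KM]. Hence a symplectomorphism conjugates $G$ into $\mathcal K$.

Every isometry of $H^2(X;\mathbb Z)$ fixing $c_1$ is induced by a holomorphic element of $\mathcal K$. We can therefore make the conjugating map homologically trivial. For these five surfaces the group of homologically trivial symplectomorphisms is connected [Gr, AM, LP, Ev]. Since $H^1(X)=0$, the map is Hamiltonian. ∎

## 3. Finite groups acting on the plane

We will use the following weight formula. Suppose a finite order $J$-holomorphic map preserves a $(k)$-sphere and fixes two points on it. If its tangent and normal eigenvalues at one point are $(a,b)$, then at the other they are
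$$(a^{-1},\,ba^{-k}).\tag{2}$$
To see this, give the normal bundle an invariant holomorphic structure, which identifies it with $\mathcal O(k)$.

Now let $X=\mathbb{CP}^2$. A *line* is a $J$-sphere of degree one. Lines are embedded. There is a unique line through two distinct points, and a unique line with a given complex tangent direction [Gr].

**Lemma 3.1.** *The fixed set of $1\ne g\in G_+$ is either three non-collinear points, or a line and a point off it. The second case holds for involutions.*

In the second case we call $g$ a *reflection*, the line its *mirror*, and the point its *centre*.

*Proof.* The fixed set is an almost complex submanifold of Euler characteristic 3. Suppose it contains a curve. A line tangent to this curve is invariant, and $g$ acts trivially on its tangent space at the point of tangency. So the line is fixed pointwise and equals the curve. Any two lines meet, so the rest of the fixed set is one point.

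Otherwise there are three fixed points. They are not collinear, since an invariant line with three fixed points is fixed pointwise.

If $g$ is an involution and $gx\neq x$, the line through $x$ and $gx$ is invariant and contains two fixed points. There are infinitely many such lines, so the fixed set is infinite. ∎

**Proposition 3.2.** *One of the following holds.*

1. *$G$ fixes a point.*
2. *$G$ permutes three non-collinear points transitively.*
3. *$G$ has a normal subgroup $W\subset G_+$ isomorphic to $W_{18}=\mathbb Z_3^2\rtimes\{\pm1\}$.*
4. *$W=G_+$ is isomorphic to $A_5$, $PSL_2(7)$ or $A_6$.*

*Proof.* If $G_+=1$, then (1) holds, because an anti-symplectic involution has Lefschetz number 1. Assume $G_+\neq1$.

A finite group acting smoothly, effectively and homologically trivially on $\mathbb{CP}^2$ is abstractly isomorphic to a subgroup of $PU(3)$ [Wi, HL]. Such a subgroup is solvable, or embeds in $GL_2(\mathbb C)$, or is one of the groups in (4) [Bl]. A nonsolvable finite subgroup of $GL_2(\mathbb C)$ has nontrivial centre. So unless (4) holds, $G_+$ contains a nontrivial elementary abelian $p$-group $A$ that is normal in $G$.

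Suppose $A$ fixes a point. It preserves two lines through that point and fixes another point on each. Thus $X^A$ contains three non-collinear points. A line containing three points of $X^A$ lies in $X^A$. By Lemma 3.1, $X^A$ is therefore three non-collinear points, or a line and a point. This gives (1) or (2).

Suppose $X^A=\emptyset$. Then $A$ contains no reflection, since it would fix the centre. For $1\ne g\in A$, the group $A$ permutes the three fixed points of $g$ cyclically. The kernel of this action is a diagonal elementary abelian group without reflections, so it is cyclic. Hence $A\cong\mathbb Z_3^2$.

We claim that $A$ is its own centralizer in $G_+$. An element centralizing $A$ can be multiplied by an element of $A$ so that it fixes all six fixed points of two generators. It is then trivial or a reflection, and in the latter case $A$ would fix its centre. This proves the claim.

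If $G$ normalizes one of the four subgroups of order 3 in $A$, we are in case (2). Otherwise the image of $G$ in $PGL_2(\mathbb F_3)=S_4$ has no fixed point, so it contains a double transposition. Every lift of a double transposition to $GL_2(\mathbb F_3)$ has square $-1$. So some element of $G_+$ acts on $A$ by $-1$. The elements of $G_+$ acting by $\pm1$ form the group in (3). ∎

## 4. Straightening with one or two rulings

### 4.1 One ruling

Suppose $X=\mathbb{CP}^2$ and $G$ fixes a point. Make $J$ integrable near that point and blow it up to get $\tilde X$. If $X=\mathbb D_1$, put $\tilde X=X$. In both cases Lemma 2.5 gives an invariant ruling $f:\tilde X\to B$, with the exceptional sphere $S$ as a section.

The complement of $S$ is a bundle of complex affine lines. Averaging gives an invariant section, which makes it a complex line bundle. Give $B$ the complex structure of $S$, and choose an invariant complex connection. This defines an invariant integrable structure $I$ on $\tilde X$ for which $S$ and all fibres are holomorphic.

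Apply Lemma 2.3 to the pullback of an area form on $B$. Then Lemma 2.4 for the plane, or interpolation for $\mathbb D_1$, shows that $J$ is straightenable relative to $D_X$.

### 4.2 Two rulings

Let $Q$ be a $G$-manifold with an invariant tame structure and two rulings $f_i:Q\to B_i$. Suppose their fibres have intersection number one and $G$ preserves the pair of rulings. By positivity of intersections, $(f_1,f_2):Q\to B_1\times B_2$ is an equivariant diffeomorphism.

**Lemma 4.1.** *Let $\pi:\tilde X\to Q$ be an equivariant admissible map, and let $R$ be a finite invariant union of fibres. Suppose that:*

- *$J$ is integrable near $R$ and $\pi^{-1}(R)$;*
- *$\pi$ is a covering away from $R$, and is finite away from the nodes of $R$.*

*Choose an invariant, positively oriented complex structure on $B_1\sqcup B_2$ for which each $f_i$ is holomorphic near its fibres in $R$. Then the product structure on $Q$ lifts to an invariant integrable structure $I$ on $\tilde X$, and one symplectic form tames both $I$ and $J$.*

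*Proof.* Near the nodes of $R$ the product structure equals $J$, so we take $I=J$ over these neighbourhoods. Away from $R$ we pull back by the covering.

Consider a point above a smooth point of $R$, lying say on the fibre $f_1=0$. There are $J$-holomorphic coordinates $(z,w)$ upstairs in which $\pi(z,w)=(z,w^e)$ and $f_1\circ\pi=w^e$. Then $(f_2\circ\pi,w)$ is a smooth chart, and it extends $I$ across $w=0$. The form $dw$ is complex linear for both structures, so they agree on $\ker d\pi$.

A product area form on $Q$ tames both $J$ and the product structure. Its pullback satisfies the hypotheses of Lemma 2.3. ∎

For the quadric, take $\pi=\mathrm{id}$ and $R=\emptyset$.

On $\mathbb D_2$ and $\mathbb D_3$, first make $J$ integrable near $D_X$. On $\mathbb D_2$, contract the middle sphere of the chain. If $G$ acts on the hexagon of $\mathbb D_3$ through a 2-group, it preserves one of the three pairs of opposite sides; contract that pair. In both cases the remaining components become $(0)$-spheres, and Lemma 2.5 gives two rulings. Apply Lemma 4.1 with $\tilde X=X$ and $R$ the image of $D_X$.

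In all three cases interpolation straightens $J$ relative to $D_X$.

### 4.3 A triangle or hexagon with a rotation of order three

We now treat case (2) of Proposition 3.2 together with the remaining groups on $\mathbb D_3$. In both situations there is an invariant cycle $T=\bigcup T_i$ of spheres, either a triangle of lines or the hexagon. Some element of $G$ rotates it by a third of a turn. Make $J$ integrable near $T$.

Let $W\subset G_+$ be the subgroup fixing all nodes of $T$. The quotient $G/W$ embeds in the product of the dihedral group of $T$ with $\{\pm1\}$. It thus has a normal subgroup $\mathbb Z_3$ whose quotient is a 2-group.

**The group $W$ acts freely off $T$.** Let $1\ne g\in W$. The sides span $H_2(X)$, so $\chi(X^g)=\chi(X)$, which is the number of nodes. The set $X^g\cap T$ consists of nodes and disjoint sides. It is a union of components of $X^g$, and it already has this Euler characteristic. Any other component is a point, because every curve meets $T$. So there is no other component.

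**A toric modification.** Let $e_i\in L=\mathbb Z^2$ generate the rays of the fan of the standard $X$, labelled by the sides of $T$. At $T_i\cap T_{i+1}$ use averaged holomorphic coordinates $(z_i,z_{i+1})$ cutting out the two sides. Identify the diagonal torus with $L_{\mathbb R}/L$ by letting $ae_i+be_{i+1}$ act as $(e^{2\pi ia},e^{2\pi ib})$.

By (2), the resulting embeddings of $W$ in $L_{\mathbb R}/L$ coincide. So $W=L'/L$ for a lattice $L'\supset L$. The group $G$ acts on $L$ by permuting the $e_i$. It preserves $L'$, because it normalizes $W$ and $L'=-L'$.

The lattice $L'$ has an automorphism of order three, so it is hexagonal for an invariant inner product. Its six shortest vectors generate a smooth invariant fan. Choose a smooth invariant fan in $L'$ refining both this fan and the original one.

Toric modifications in the charts at the nodes now give an equivariant resolution $Y_1\to X/W$. The preimage of $T/W$ is a cycle of spheres. Its self-intersection numbers are those prescribed by the fan, because they are computed from the numbers $T_i^2$ and these local models.

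A refinement of smooth two-dimensional fans is a sequence of blow-ups. We can therefore contract components of the cycle, equivariantly, to obtain a tame manifold $Y_6$ containing a hexagon of $(-1)$-spheres. It has $b_1=0$ and $b_2=4$. The intersection matrix of the hexagon has rank 4, so the sides span rational homology.

**A fixed point.** A generator of $\mathbb Z_3$ rotates this hexagon without fixed points. Its trace is 0 on the vector space with the six sides as basis, and $-1$ on the two-dimensional space of relations. So its Lefschetz number is 3. It fixes no curve, because every curve meets the hexagon. It therefore has exactly three fixed points, and the quotient 2-group fixes one of them, say $o$.

Make $J$ integrable near $o$. Blow up $o$ in $Y_1$ and in $Y_6$ to get $Y$ and $Y_5$, with exceptional sphere $S$.

**Two rulings.** Contracting three alternate sides of $Y_6$ gives a tame manifold with $b_2=1$ and a triangle of $(1)$-spheres. By McDuff's theorem [Mc], this is a symplectic projective plane with a triangle of lines. The lines from $o$ to the three vertices give three disjoint $(-1)$-spheres in $Y_5$. Each meets $S$ and one pair of opposite sides once, and misses the other sides. These intersection numbers determine the three spheres, so their union is invariant.

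Make $J$ integrable near these spheres by Lemma 2.1(b), and contract them. We obtain a tame manifold $Q$ with $b_2=2$. The six sides become $(0)$-spheres, three in each of two rulings, and $S$ becomes a section of both rulings.

Identify both bases with the complex curve $S$. Apply Lemma 4.1 to $\tilde X\to Y\to Q$, where $\tilde X$ is as in (1) and $R$ is the union of the six fibres. The curve $S$ is the diagonal of $S\times S$, so it is holomorphic for the product structure. The preimage of $T$ and all exceptional curves of $\beta$ lie over $R\cup S$, so they are $I$-holomorphic. By Lemma 2.4, $J$ is straightenable relative to $T$.

## 5. The four exceptional quotients

It remains to treat cases (3) and (4) of Proposition 3.2. So $X=\mathbb{CP}^2$, and $W$ is $W_{18}$, $A_5$, $PSL_2(7)$ or $A_6$. We use the following standard facts about these groups.

- All involutions are conjugate. Their centralizers are dihedral of order 4 in $A_5$, dihedral of order 8 in $PSL_2(7)$ and $A_6$, and of order 2 in $W_{18}$.
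- The conjugacy classes of cyclic subgroups of order greater than 2 have orders $(3,3,3,3)$, $(3,5)$, $(3,4,7)$ and $(3,3,4,5)$ respectively.
- Every element of order 3, 4 or 5 is inverted by an involution. The normalizer of a subgroup of order 3 is $W_{18}$ in $W_{18}$ and $A_6$, and is $S_3$ in the other two groups. The normalizer of a subgroup of order 7 is $\mathbb Z_7\rtimes\mathbb Z_3$.
- Every subgroup is cyclic or dihedral, or contains $\mathbb Z_3^2$, $A_4$ or $\mathbb Z_7\rtimes\mathbb Z_3$.

By Lemma 2.1, make $J$ integrable near the isolated fixed points of elements of $W$ and the intersections of mirrors, and then near the mirrors. Let $\mu:Y\to X/W$ be the minimal resolution. Let $\Delta\subset Y$ be the strict transform of the image of the mirrors, and let $r$ be the number of involutions in $W$. We write $[a_1,\dots,a_l]$ for a chain of spheres with self-intersections $-a_i$.

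**Lemma 5.1.** *The curve $\Delta$ is irreducible and rational. Its singularities have the form $y^2=x^n$. These singularities and the exceptional chains of $\mu$ are as follows.*

| $W$ | $r$ | exceptional chains | values of $n$ | $K_{X/W}^2$ |
|---|---|---|---|---|
| $W_{18}$ | 9 | $[2]$ | $3,3,3,3$ | $8$ |
| $A_5$ | 15 | $[2,2],\ [2,3]$ | $2,3,5$ | $27/5$ |
| $PSL_2(7)$ | 21 | $[2],\ [2,2],\ [2,2,3]$ | $3,4$ | $24/7$ |
| $A_6$ | 45 | $[2],\ [2,3]$ | $3,3,4,5$ | $32/5$ |

*In the last two rows, $\Delta$ meets the chain $[2]$ once, transversely. It meets no other exceptional curve.*

*Proof.* Every element of order greater than 2 is conjugate to a different power of itself. It cannot be a reflection, because conjugation preserves the normal eigenvalue along the mirror. So the reflections are exactly the involutions, and $\Delta$ comes from a single line.

A stabilizer acts faithfully on $\mathbb C^2$. The groups $A_4$ and $\mathbb Z_7\rtimes\mathbb Z_3$ have no such representation, and a faithful representation of $\mathbb Z_3^2$ contains reflections. Hence all stabilizers are cyclic or dihedral.

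A dihedral stabilizer of order $2n$, $n\ge2$, acts as a reflection group, with invariants $x=uv$ and $y=u^n+v^n$. The quotient is smooth there, with branch curve $y^2=4x^n$.

Let $g$ have order $n\in\{3,4,5\}$. An involution inverting $g$ fixes one of the three fixed points of $g$. The stabilizer of this point is dihedral of order $2n$, and $g$ has eigenvalues $(\zeta,\zeta^{-1})$ there. The involution exchanges the two eigendirections, and hence the other two fixed points. By (2), $g$ has type $\frac1n(1,2)$ at those two points.

- For $n=5$ their stabilizer is cyclic, and they give the chain $[2,3]$.
- For $n=4$ their stabilizer is cyclic and acts by $(u,v)\mapsto(iu,-v)$. This gives the chain $[2]$, which the image of the mirror $u=0$ meets once, transversely.
- For $n=3$ in $A_5$ and $PSL_2(7)$, their stabilizer is cyclic, and they give $[2,2]$.
- For $n=3$ in $W_{18}$ and $A_6$, the subgroup $\mathbb Z_3^2$ permutes the three fixed points transitively. So all three are dihedral points in one orbit.

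For $g$ of order 7, the normalizer permutes the three fixed points transitively. By (2), the weights are the differences of a three-element subset of $\mathbb Z_7$. Up to affine maps this subset is $\{0,1,2\}$ or $\{0,1,3\}$. In the first case exactly one fixed point has determinant one, contradicting transitivity. The second case gives $\frac17(1,3)$, with chain $[2,2,3]$.

Any remaining point whose stabilizer is neither trivial nor generated by a local reflection is the centre of an involution. The stabilizer of a centre is the centralizer of the involution. This gives $[2]$ for $W_{18}$, the value $n=2$ for $A_5$, and the point with $n=4$ already found for the other two groups.

Finally, by the ramification formula, $K_{X/W}$ pulls back to $-(r+3)H$, where $H$ is the class of a line. So $K_{X/W}^2=(r+3)^2/|W|$. ∎

Let $S\subset Y$ be the exceptional curve for $W_{18}$, the $(-2)$-curve of $[2,3]$ for $A_5$, the middle curve of $[2,2,3]$ for $PSL_2(7)$, and the $(-3)$-curve for $A_6$. It is invariant and disjoint from $\Delta$.

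**Lemma 5.2.** *After a small change of $J$, there is an invariant fibration $f:Y\to B\cong S$ by holomorphic spheres, with section $S$ and fibre class $F$ satisfying $\Delta\cdot F=3$. Its reducible fibres are chains of two possible types:*

- *type $m=2$: the chain $[2,1,2]$, with multiplicities $(1,2,1)$;*
- *type $m=3$: the chain $[3,1,2,2]$, with multiplicities $(1,3,2,1)$.*

*In each chain, $S$ meets the first curve, and $\mu$ contracts all curves except the $(-1)$-sphere. The types occurring in the four rows are, respectively: none; $3$; $2$ and $3$; $2$. Each listed type occurs once. The structure $J$ is integrable and $f$ is holomorphic near these fibres.*

*Proof.* **Rationality.** Let $C_i$ be the exceptional curves of $\mu$, and put $M=(-C_i\cdot C_j)$. Write
$$\kappa=\mu^*K_{X/W}=K_Y+\sum d_iC_i .$$
The class $\kappa$ spans the orthogonal complement of the $C_i$. The $d_i$ vanish on $[2]$ and $[2,2]$. They are $(\frac15,\frac25)$ on $[2,3]$ and $(\frac17,\frac27,\frac37)$ on $[2,2,3]$.

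The branch curve pulls back to $2rH$ on $X$. Its total transform in $Y$ therefore has class $-\frac{2r}{r+3}\kappa$. So $-K_Y$ is a positive rational combination of curves, and $K_Y\cdot[\Omega]<0$ for any taming form $\Omega$. By Liu's theorem [Liu], $Y$ is a blow-up of a rational or ruled symplectic manifold. It is rational because $b_1=0$.

For $W_{18}$ we have $b_2=2$ and a class of square $-2$, so $Y=S^2\times S^2$. For every tame structure, the factor class of smaller area is represented by the fibres of a ruling [Gr, AM]. The sphere $S$ is a section of it.

**Finding a reducible fibre.** In the other cases $b_2\geq4$. On such a rational manifold, for every tame structure, an exceptional class of minimal area is represented by a $(-1)$-sphere [Pi, Lemma 1.2].

Let $E$ be any $(-1)$-sphere, and put $v_i=E\cdot C_i\ge0$ and $q=v^TM^{-1}v$. We have $-\kappa\cdot E=1-\sum d_iv_i$. This number is positive, because $E$ corresponds to a curve in $X$. Projecting $E$ to the line spanned by $\kappa$ gives
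$$q-1=\frac{(1-\sum d_iv_i)^2}{\kappa^2},\qquad\text{so}\qquad 1<q\le1+\frac1{\kappa^2}<\frac43.\tag{3}$$
The blocks of $M^{-1}$ are
$$\frac12,\qquad \frac13\begin{pmatrix}2&1\\1&2\end{pmatrix},\qquad \frac15\begin{pmatrix}3&1\\1&2\end{pmatrix},\qquad \frac17\begin{pmatrix}5&3&1\\3&6&2\\1&2&3\end{pmatrix}.$$
If $E$ met one chain at least twice, that chain would contribute at least $7/5$ to $q$. So $q$ is a sum of diagonal entries from distinct blocks. The bounds in (3) leave these possibilities:

- for $A_5$: $q=\frac23+\frac25$;
- for $A_6$: $q=\frac12+\frac35$;
- for $PSL_2(7)$: $q=\frac12+\frac57$, $q=\frac23+\frac37$ or $q=\frac12+\frac23$.

The last value violates the equation in (3). In each remaining case $E$ completes a chain of the stated type.

Let $F$ be the class of this chain with its multiplicities. It has zero intersection with each component of the chain, and hence nonnegative intersection with every curve. Consequently:

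$(*)$ *A connected effective curve in the class $F$ is either disjoint from the chain or supported on it.*

We have $K_Y\cdot F=-2$, $F\cdot S=1$, and $F\cdot C_i=0$ for $C_i\ne S$. These equations determine $F$. The image of the chain under $g\in G$ therefore has class $F$, and it contains the same first curve. By $(*)$, the chain is invariant. Make $J$ integrable near $E$ by Lemma 2.1(b). The chain contracts to its first curve, which becomes a $(0)$-sphere.

**The second fibre for $PSL_2(7)$.** Nearby spheres show that $F$ is the class of a $(0)$-sphere in $Y$. Its Gromov–Witten invariant with one point constraint is then 1 [Mc, MS]. So a stable curve in the class $F$ passes through every point.

Take a point on a curve $C_i\ne S$ outside the first chain. Since $F\cdot C_i=0$, the stable curve contains $C_i$. It is therefore reducible, and by $(*)$ it is disjoint from the first chain.

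One of its components $E'$ has $K_Y\cdot E'<0$. We have $E'\cdot F=0$. Also, $E'$ is not a multiple of the primitive class $F$, because it has smaller area. Since $b^+=1$, it follows that $E'^2<0$. By adjunction, $E'$ is a $(-1)$-sphere. It misses the first chain, so it completes a chain of the other type, again in the class $F$. Treat this chain in the same way.

**Conclusion.** Contracting the chains to their first curves leaves $b_2=2$ in every case. Lemma 2.5 now gives $f$. It is invariant, because the equations above determine $F$. Finally, if $d_S$ is the coefficient $d_i$ of $S$, then
$$\Delta\cdot F=\frac{2r}{r+3}(2-d_S)=3$$
for $(r,d_S)=(9,0),(15,\frac15),(21,\frac27),(45,\frac25)$. ∎

In a reducible fibre, the equation $\Delta\cdot F=3$ and Lemma 5.1 give $\Delta\cdot E=1$. So the singular points of $\Delta$ lie on smooth fibres. Each has multiplicity two, so they lie on distinct fibres. Make $J$ integrable near these fibres by Lemma 2.1(b), and take the fibration for the new $J$. These fibres and the chains are still fibres.

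Call the images in $B$ of the singular points of $\Delta$ *cusps*, of *width* $n$. Call the images of the chains *cone points*, of *order* $m$. Let $\Sigma$ be the set of all these points, and put $B^*=B\setminus\Sigma$.

**Lemma 5.3.** *Over $B^*$, the curve $\Delta$ is transverse to the fibres. At a singular point of $\Delta$, its intersection multiplicity with the fibre is two. In a reducible fibre, the point $\Delta\cap E$ lies on no other component.*

*Proof.* By positivity of intersections, the normalization of $\Delta$ maps to $B$ with finite fibres and positive local degrees. This map is therefore a topological branched covering $S^2\to S^2$ of degree three. Its total ramification is 4.

A singular point with odd $n$ contributes at least 1, and a fibre of type $m$ contributes at least $m-1$. In each row of the table these lower bounds add up to 4. So they are equalities, and there is no other ramification. The three assertions follow. ∎

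## 6. Straightening the exceptional quotients

Give $B$ the complex structure of $S$. Let $B^\circ$ be the orbifold obtained by removing the cusps and giving each cone point its order. Let $d$ be the sum of the widths. The data are:

| $W$ | widths | cone orders | $d$ | $-\chi(B^\circ)$ |
|---|---|---|---|---|
| $W_{18}$ | $3,3,3,3$ | none | 12 | $2$ |
| $A_5$ | $2,3,5$ | $3$ | 10 | $5/3$ |
| $PSL_2(7)$ | $3,4$ | $2,3$ | 7 | $7/6$ |
| $A_6$ | $3,3,4,5$ | $2$ | 15 | $5/2$ |

So $B^\circ=\mathbb U/\Pi$ for a hyperbolic plane $\mathbb U$ and a lattice $\Pi$, and in every case
$$\operatorname{area}(B^\circ)=d\cdot\frac\pi3=d\cdot\operatorname{area}\big(\mathbb H/PSL_2(\mathbb Z)\big).\tag{4}$$
Let $\Gamma$ be the group of pairs consisting of an element of $G/W$ and a lift to $\mathbb U$ of its action on $B^\circ$.

### Step 1. The period map

For $b\in B^*$, the fibre minus $S$ is a complex affine line containing three points $y_1,y_2,y_3$ of $\Delta$. After ordering them locally, put
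$$\lambda(b)=\frac{y_3-y_1}{y_2-y_1}\in\mathbb C\setminus\{0,1\}.$$
This function is smooth, and it is holomorphic near $\Sigma$. To study it at a point of $\Sigma$, contract the chain if there is one. Then use holomorphic product coordinates $(t,y)$ with $f=t$ and $S=\{y=\infty\}$.

At a cusp of width $n$, exactly two of the points collide, by Lemma 5.3. The square of their difference vanishes to order $n$. So the $j$-invariant of $\lambda$ has a pole of order $n$.

At a cone point, the chain arises from $m$ blow-ups over $(0,0)$, each on the strict transform of $t=0$. Near $\Delta\cap E$ there are coordinates $(s,\eta)$ on $Y$ with $t=s^m$ and $y=s\eta$. The branch of $\Delta$ there is
$$y(s)=\eta_0s+\eta_1s^2+\cdots,\qquad\eta_0\ne0 .$$
For $m=3$, the three points are $y(s),y(\zeta s),y(\zeta^2s)$, where $\zeta=e^{2\pi i/3}$. For $m=2$, they are $y(s)$, $y(-s)$, and a third point $\eta_2s^2+\cdots$ on the branch meeting the last curve of the chain. In the two cases we get
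$$\lambda=1+\zeta+(1-\zeta)\frac{\eta_1}{\eta_0}s+O(s^2),\qquad \lambda=\frac12+\frac{\eta_1-\eta_2}{2\eta_0}s+O(s^2).\tag{5}$$

Thus the ordering and $\lambda$ are globally defined on $\mathbb U$. Lift $\lambda$ through the modular covering $\mathbb H\to\mathbb C\setminus\{0,1\}$ to a smooth map $\tau:\mathbb U\to\mathbb H$.

The group $\Gamma$ acts on $\lambda$ by reorderings and complex conjugation. Lifting these actions gives a homomorphism $\rho:\Gamma\to PGL_2(\mathbb Z)$ for which $\tau$ is equivariant. Here $PGL_2(\mathbb Z)$ acts on $\mathbb H$ by holomorphic and antiholomorphic isometries, and $\rho(\Pi)\subset PSL_2(\mathbb Z)$.

At a cusp of width $n$, in suitable upper half plane coordinates, $\tau$ is holomorphic and
$$\tau(z)=nz+\text{const}+O(e^{-2\pi\operatorname{Im}z}).\tag{6}$$
In particular, the holonomy of each cusp is parabolic.

### Step 2. An equivariant diffeomorphism

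**Lemma 6.1.** *There is an orientation-preserving $\rho$-equivariant diffeomorphism $\delta:\mathbb U\to\mathbb H$.*

This is the equality case of the Milnor–Wood inequality (compare [BIW]). We give a proof by Thurston's method of straightening triangles.

*Proof.* The $j$-invariant defines a map $B\to\mathbb{CP}^1$ whose poles are exactly the cusps. It has degree $d$. By (4),
$$\int_{B^\circ}\tau^*dA=\operatorname{area}(B^\circ).\tag{7}$$
The induced map $B^\circ\to\mathbb H/\rho(\Pi)$ is proper. All $d$ preimages of a large value of $j$ count positively, so this map has positive degree and is onto. Hence $\rho(\Pi)$ has index at most $d$ in $PSL_2(\mathbb Z)$.

Define $\partial\tau$ on the parabolic points of $\Pi$ by sending each to the fixed point of its holonomy. This map is $\Gamma$-equivariant. Its image is dense in $\partial\mathbb H$, because $\rho(\Pi)$ is a lattice.

Take a torsion-free subgroup $\Pi'\subset\Pi$ of finite index and a geodesic ideal triangulation of $\mathbb U/\Pi'$. For an oriented edge $e$ in $\mathbb U$, close up $\tau(e)$ by the geodesic between its endpoints, omitting the geodesic if the endpoints coincide. Let $a(e)$ be the signed area enclosed. It is finite by (6), is $\Pi'$-invariant, and changes sign when $e$ is reversed.

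The integral of $\tau^*dA$ over a triangle is the sum of its three edge terms $a(e)$ and the signed area of the ideal triangle spanned by the images of its vertices. This last area is $\pi$, $0$ or $-\pi$. When we sum over the triangles of $\mathbb U/\Pi'$, the edge terms cancel. Each triangle of the triangulation has area $\pi$, so (7) forces every image triangle to be nondegenerate and positively oriented.

Adding adjacent triangles one at a time shows that $\partial\tau$ is injective and preserves cyclic order. Its domain and image are dense, so it extends to a $\Gamma$-equivariant homeomorphism of circles. The Douady–Earle extension of a circle homeomorphism is a diffeomorphism of the open disc, and is natural under conformal and anticonformal automorphisms [DE]. Take $\delta$ to be this extension. ∎

### Step 3. Adjusting $J$ at the cone points

Cone points occur only when $W=G_+$, so in this step $|G/W|\le2$. Let $p\in\mathbb U$ lie over a cone point. Both $\tau(p)$ and $\delta(p)$ are the unique fixed point of $\rho(\Pi_p)$, so they coincide.

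Take the polar decomposition $d\delta_p=UP$. The isometry $U$ is complex linear and intertwines the actions of the stabilizer $\Gamma_p$. The positive operator $P$ commutes with $\Gamma_p$. We will change $J$ so that
$$d\tau_p=U.\tag{8}$$

In the coordinates $(s,\eta)$, put
$$h(s,\eta)=(s,\ \eta+cs\chi(\eta)),$$
where $c\in\mathbb C$ and $\chi$ is a radial cutoff about $\eta_0$, with small support and equal to 1 near $\eta_0$. Extended by the identity, $h$ is a fibre-preserving diffeomorphism of a neighbourhood of the reducible fibre.

The integrable structure $h^*J$ agrees with $J$ along $s=0$ and wherever $\chi$ is locally constant. Interpolate between $h^*J$ near $s=0$ and $J$ outside $|s|<\varepsilon$. For fixed $c$, this change is arbitrarily $C^0$-small as $\varepsilon\to0$. It is supported away from $\Delta$ and the exceptional curves of $\mu$. It preserves the fibration, as well as integrability of $J$ and holomorphicity of $f$ near the special fibres. It changes neither $\rho$ nor $\delta$.

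Its effect in (5) is to replace $\eta_1$ by $\eta_1+c$. So a unique $c$ gives (8).

Suppose $G/W$ contains an antiholomorphic involution. Choose $t$ and $y$ so that it acts by conjugation. After changing the sign of $t$ if necessary, we can choose $s$ and $\eta$ with the same property. Condition (8) is then a real affine equation for $c$. So $c$ is real, and the change of $J$ is invariant.

### Step 4. Matching $\delta$ with $\tau$ near $\Sigma$

We claim that there is an equivariant orientation-preserving diffeomorphism $\tau_1:\mathbb U\to\mathbb H$ equal to $\tau$ over a neighbourhood of $\Sigma$.

At a point $p$ over a cone point, the germ $\delta^{-1}\tau$ has derivative $P^{-1}$. It is $\Gamma_p$-equivariantly isotopic to the identity: rescale it to its derivative, and then follow the linear path to the identity. By isotopy extension, it is the germ of an equivariant diffeomorphism supported near $p$.

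At a cusp with stabilizer $H\subset\Gamma$, choose a horoball $V_0$ disjoint from its translates by $\Gamma\setminus H$. By (6), $\delta^{-1}\tau$ embeds a sufficiently deep horoball $V_1$ equivariantly onto a neighbourhood $V_2\subset V_0$ of the cusp.

Modulo $H$, the strips $V_0\setminus V_1$ and $V_0\setminus V_2$ are both annuli, or both rectangles with two mirror sides. So both strips are equivariantly products of a line and an interval. The boundary identifications are $H$-equivariant increasing diffeomorphisms of the line, and these form a convex set. The germ of $\delta^{-1}\tau$ at the cusp therefore extends to an equivariant diffeomorphism of $V_0$ that is the identity near $\partial V_0$.

Transport these corrections by $\Gamma$ and compose with $\delta$. The result is $\tau_1$.

### Step 5. The integrable structure

Join $\tau$ to $\tau_1$ by the geodesic homotopy in $\mathbb H$. It is equivariant, and stationary near $\Sigma$. It gives paths $\lambda_u(b)$ of cross-ratios.

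Lift each path to a motion $y_1(u),y_2(u),y_3(u)$ of distinct points in the affine fibre, as follows. Keep the barycentre fixed, take it as origin, and require $\sum\dot y_k\overline{y_k}=0$. This is horizontal lifting for the Hopf connection on $\mathbb C^2\setminus0\to\mathbb{CP}^1$. It is natural under reordering and under affine and anti-affine maps.

Extend the velocities to a time-dependent vertical vector field on $Y$. Choose it to be fibrewise constant near each moving point, and zero near $S$ and near $f^{-1}(\Sigma)$. Average it over $G$, and let $\Phi$ be its time-one flow. Then $\Phi$ is an equivariant fibre-preserving diffeomorphism that is fibrewise holomorphic near $\Delta\cup S$.

Over a small open subset of $B^*$, put
$$\xi=\frac{\Phi(y)-y_1(1)}{y_2(1)-y_1(1)}\in\mathbb{CP}^1 .$$
Since $\tau_1$ is a diffeomorphism, $(\lambda_1\circ f,\xi)$ is a local diffeomorphism to $(\mathbb C\setminus\{0,1\})\times\mathbb{CP}^1$. It takes $\Delta\cup S$ to the four sections $\xi=0,1,\lambda_1,\infty$. Reordering the points changes this map by a biholomorphism. Each $g\in G$ changes it holomorphically or antiholomorphically, according to $\epsilon(g)$.

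These maps therefore define an invariant integrable structure $I$ on $f^{-1}(B^*)$. Near the special fibres we have $\Phi=\mathrm{id}$ and $\lambda_1=\lambda$, so the maps are $J$-holomorphic there. Hence $I$ extends to $Y$ and equals $J$ near $f^{-1}(\Sigma)$.

### Step 6. Returning to $X$

We lift $I$ to the manifold $\tilde X$ of (1). Near the preimages of the special fibres, the lift is $J$.

Over $B^*$, the map $\pi$ is finite and branched only along the smooth curve $\Delta\cup S$. At a ramification point it has the form $(z,w)\mapsto(z,w^e)$ in $J$-holomorphic coordinates. Let $\xi_0$ be whichever of $\xi$, $\xi-1$, $\xi-\lambda_1$, $1/\xi$ defines the branch curve there.

Both $\xi_0$ and the coordinate $w^e$ are smooth local functions on $Y$. Both are $J$-holomorphic on the fibres, with a simple zero on the branch curve. By Cauchy's formula on the fibres, $\xi_0=w^ea$ with $a$ smooth and nowhere zero. So $(\lambda_1\circ f\circ\pi,\ w\,(a\circ\pi)^{1/e})$ is a smooth chart on $\tilde X$, and it extends the lifted structure.

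We obtain an invariant integrable structure $I$ on $\tilde X$. The exceptional curves of $\beta$ lie over $S$ or over the special fibres, so they are $I$-holomorphic.

Over $B^*$, the map $f\circ\pi$ is a submersion. Its fibres are holomorphic for both $I$ and $J$, with the same orientation and coorientation. Near the remaining fibres $I=J$ and $f\circ\pi$ is holomorphic. So Lemma 2.3 applies to the pullback of an area form on $B$. By Lemma 2.4, $J$ is straightenable on $X$.

**Proof of the Theorem.** Section 4 gives a straightenable invariant $\omega$-tame structure on the quadric, on $\mathbb D_1$, $\mathbb D_2$ and $\mathbb D_3$, and on the plane in cases (1) and (2) of Proposition 3.2. Sections 5 and 6 give one in cases (3) and (4). Proposition 2.6 completes the proof. ∎
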